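\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage{tikz-cd}
\usepackage{hyperref}

\def\CC{\mathbb C}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\VV{\mathbb V}
\def\Fl{\overline{\mathbb F}_\ell}
\def\oo{\mathfrak o}\def\CO{\mathcal O}\def\CS{\mathcal S}\def\cW{\mathcal W}
\def\CA{\mathcal A}\def\CB{\mathcal B}\def\CF{\mathcal F}\def\CE{\mathcal E}\def\CI{\mathcal I}\def\CK{\mathcal K}
\def\hG{\widehat G}\def\hM{\widehat M}\def\hP{\widehat P}\def\hg{\widehat{\mathfrak g}}
\def\Hom{\mathrm{Hom}}\def\RHom{\mathrm{RHom}}\def\End{\mathrm{End}}
\def\Rep{\mathrm{Rep}}\def\IndCoh{\mathrm{IndCoh}}\def\Eis{\mathrm{Eis}}\def\LLC{\mathrm{LLC}}
\def\Fr{\mathrm{Fr}}\def\gen{\mathrm{gen}}\def\der{\mathrm{der}}\def\res{\mathrm{res}}\def\tp{\mathrm{top}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\SO{\mathrm{SO}}\def\Sp{\mathrm{Sp}}\def\GSp{\mathrm{GSp}}\def\GSO{\mathrm{GSO}}
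\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\len}{length}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Generic categorical local Langlands]{The generic categorical local Langlands correspondence:\\ integral coefficients and similitude groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Helm, Solleveld and Xu embedded the generic Bernstein blocks of complex representations of several families of quasi-split $p$-adic groups into ind-coherent sheaves on the stack of $L$-parameters. We strengthen their theorem in two directions. For quasi-split unitary, symplectic and special orthogonal groups we construct the embedding with \emph{integral} and with \emph{mod $\ell$} coefficients, for every prime $\ell\nmid 2p$, banal or not. Over $\CC$ we extend it to all quasi-split groups whose derived group is covered by a product of special linear, special unitary, symplectic and special orthogonal groups. These include $\GSp_{2n}$, $\mathrm{PSp}_{2n}$, $\GSO_{2n}$ and $\mathrm{PSO}_{2n}$, which they left open. There is no restriction on $p$ or on the depth, and the unipotent categorical correspondence is not used.
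\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview and main results}
Let $G$ be a quasi-split connected reductive group over a finite extension $F$ of $\QQ_p$. The categorical local Langlands conjecture predicts that the derived category of smooth representations of $G(F)$ embeds into ind-coherent sheaves on the stack $X_G$ of $L$-parameters \cite{Hel,BZCHN,Zh1,FS}. Zhu and Fargues--Scholze make this prediction over rings of $\ell$-adic integers. The integral form says more than the complex one. When $\ell$ is not banal, that is, when it divides the pro-order of a compact subgroup, congruences tie different Bernstein blocks together, and they must tie the components of $X_G$ together in the same way.

Fix a Whittaker datum. A standard Levi subgroup $M$ then has a Gelfand--Graev representation $\cW_M$. For a coefficient ring $\Lambda$, let $\Rep_\Lambda(M)^\gen$ be the full stable subcategory of the derived category of smooth $\Lambda[M]$-modules generated under colimits by the representations $i_Q^M\cW_L$, where $Q=LU_Q$ runs over the standard parabolic subgroups of $M$. For $\Lambda=\CC$ this is the product of the generic Bernstein blocks \cite[Lemma 2.1]{HSX}. The correspondence $X_L\xleftarrow{r_Q}X_Q\xrightarrow{\pi_Q}X_M$ defines the functor $\Eis_Q=(\pi_Q)_*r_Q^*$.

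\begin{conj}[Generic categorical correspondence over $\Lambda$]\label{conj}
There are fully faithful functors
\[
\LLC_M:\Rep_\Lambda(M)^\gen\hookrightarrow\IndCoh(X_{M,\Lambda}),
\]
indexed by the standard Levi subgroups $M$ of $G$, with $\LLC_M(\cW_M)\cong\CO_{X_M}$ and $\LLC_M\circ\, i_Q^M\cong\Eis_Q\circ\LLC_L$.
\end{conj}

Helm, Solleveld and Xu \cite[Theorem 1.2]{HSX} prove this for $\Lambda=\CC$ when $G$ is $\GL_n$, $\SL_n$, $\mathrm{PGL}_n$, $G_2$, or a unitary, symplectic, special orthogonal or general spin group. In this paper a \emph{classical group} is one of the quasi-split groups
\[
\mathrm U_n,\quad \Sp_{2n},\quad \SO_n,\quad \SO_{2n}^*,
\]
where the star indicates a non-split form. Ramified forms are allowed. Our first result is the integral version of their theorem for these groups.

\begin{thm}\label{thm:A}
Let $G$ be a classical group and let $\ell\nmid 2p$ be a prime. Then Conjecture \ref{conj} holds over every Noetherian $W(\Fl)$-algebra $\Lambda$. In particular it holds over $W(\Fl)$ and over $\Fl$.
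\end{thm}

Our second result confirms the expectation of \cite[Remark 1.3]{HSX}, for a larger class of groups.

\begin{thm}\label{thm:B}
Suppose that the derived group of $G$ is a central quotient of a product of Weil restrictions of semisimple groups among $\SL_n$, $\mathrm{SU}_n$, $\Sp_{2n}$, $\SO_n$, $\SO^*_{2n}$. Then Conjecture \ref{conj} holds over $\CC$. In particular it holds for the quasi-split forms of $\GSp_{2n}$, $\mathrm{PSp}_{2n}$, $\GSO_{2n}$, $\mathrm{PSO}_{2n}$ (other than triality forms), $\mathrm{GU}_n$, $\mathrm{SU}_n$ and $\mathrm{PU}_n$.
\end{thm}

Both theorems are deduced from a criterion valid for all quasi-split groups. Its first part is a form of \cite[Theorem 1.6]{HSX}, with a different proof.

\begin{thm}\label{thm:C}
Let $G$ be quasi-split, with a generic supercuspidal correspondence $\Phi$ (Definition \ref{def:Phi}).
\begin{enumerate}
\item Conjecture \ref{conj} holds over $\CC$.
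\item Suppose that $\ell\nmid p\cdot|\pi_1(\hG)_{\mathrm{tors}}|$ and that $\Phi$ is integral at $\ell$ (Definition \ref{def:integral}). Then Conjecture \ref{conj} holds over every Noetherian $W(\Fl)[\sqrt q]$-algebra.
\end{enumerate}
\end{thm}

We do not obtain the whole conjecture. Nothing is proved here about non-generic blocks, nor, beyond Theorem \ref{thm:C}, about spin or exceptional groups. Theorem \ref{thm:A} omits $\ell=2$, and Theorem \ref{thm:B} is proved only over $\CC$. Like the results of \cite{HSX} on classical groups, these two theorems take as input the endoscopic classification \cite{Ar,Mok}, whose proof at present assumes the twisted weighted fundamental lemma.

\subsection{Strategy and further technical results}
The method of \cite{HSX} identifies an extended affine Hecke algebra on each side. We work without presentations of the algebras, since none is at hand at non-banal primes. For a standard parabolic subgroup $P=MU_P$ put
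\[
\Pi_P=i_P^G\cW_M,\qquad \CS_P=(\pi_P)_*\CO_{X_P},\qquad E_M=\End(\cW_M),\qquad B_M=\Gamma(X_M,\CO).
\]
The functor $\VV=\Hom(\cW_G,-)$ sends $\Pi_P$ to $E_M$, and the global sections functor $\Gamma$ sends $\CS_P$ to $B_M$. We show that both functors are faithful on these objects, even modulo $\ell$. The spaces $\Hom(\Pi_P,\Pi_Q)$ and $\Hom(\CS_P,\CS_Q)$ thereby become saturated lattices of operators between commutative rings. Over $\CC$ they are reflexive modules, and a computation in codimension one shows that they coincide. By saturation they coincide integrally as soon as the rings do. This leaves the following statement, which is the case $P=Q=G$ of full faithfulness.

\begin{thm}\label{thm:D}
Let $G$ be a classical group and $\ell\nmid2p$. The local Langlands correspondence induces isomorphisms $B_M\cong E_M$ of $W(\Fl)$-algebras, for all standard Levi subgroups $M$.
\end{thm}

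Known results give $B_G\subset E_G$. By induction, the kernel of this map modulo $\ell$ consists of functions that vanish on all proper Levi subgroups. On each piece of $X_G$ such functions form a module whose socle is at most a line. If the piece carries a supercuspidal parameter, the formal degree formula shows that this line survives in $E_G/\ell$. Otherwise we conclude by comparing lengths.

\subsection{Relation to other work}
In characteristic zero, Conjecture \ref{conj} was proved for $\GL_n$ in \cite{BZCHN}. Zhu \cite{Zh2} treats depth zero representations of unramified groups, and the unipotent part modulo large $\ell$. Hansen and Mann \cite{HaM} give a conditional approach to the Fargues--Scholze equivalence, and Bertoloni Meli and Koshikawa \cite{BMK} analyse the spectral category. Zou \cite{Zo} has integral results for $\GL_n$ at parameters of Langlands--Shahidi type.

The isomorphism $B_G\cong E_G$ is the ``local Langlands correspondence in families''. Helm and Moss \cite{HM} proved it for $\GL_n$. Dat, Helm, Kurinczuk and Moss \cite{DHKM3} conjectured it in general and proved it for classical groups at banal primes. For the inclusion $B_G\subset E_G$ we rely on \cite{FS,DvHKZ} and on Girsch--Kurinczuk \cite{GK}.

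Several ideas below have precedents. The use of $\VV$ is modelled on Soergel's functor and on the polynomial representation of affine Hecke algebras. The weight argument of \S\ref{sec:spectral} is of the kind used by Teleman and Halpern-Leistner \cite{HL}. Lemma \ref{lem:top} is a modular variant of the decompositions of \v Spenko and Van den Bergh \cite{SVdB}. Saturation and induction over Levi subgroups occur in Helm's work \cite{He}, and trace forms on Gelfand--Graev algebras of finite groups in \cite{LS}. The lifting argument in the Appendix follows Bin Xu \cite{Xu}.

\subsection{Organization of the paper}
Section \ref{sec:prelim} states the foundational results that we quote. Sections \ref{sec:spectral} and \ref{sec:aut} prove faithfulness on the two sides, and \S\ref{sec:complex} compares the two sides over $\CC$. Sections \ref{sec:cusp} and \ref{sec:D} prove Theorem \ref{thm:D}. The functors are constructed in \S\ref{sec:main}. The Appendix supplies the correspondences $\Phi$.

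\subsection{Notation and conventions}
We write $q$ for the residue cardinality of $F$, and $W_F\supset I_F\supset P_F$ for its Weil, inertia and wild inertia groups. The element $\Fr$ is an \emph{arithmetic} Frobenius, and we normalize reciprocity so that it corresponds to a uniformizer. Our Langlands parameters are therefore the usual ones composed with the Chevalley involution. With the usual normalization one would pair $\Eis_P$ with $i_{\overline P}^G$, as in \cite{Hel}.

Put $k=\Fl$ and $\oo=W(k)[\sqrt q]$, with uniformizer $\varpi$ and fraction field $K$. For odd $\ell$ we have $\oo=W(k)$. Fix an isomorphism $\overline K\cong\CC$ making $\sqrt q$ positive, and let $\bar\oo$ be the integral closure of $\oo$ in $\overline K$. Objects are defined over $\oo$ unless a subscript or the context indicates an extension of scalars. Induction and Jacquet functors are normalized, and functors on sheaves are derived. The letters $P,Q$ denote standard parabolic subgroups with Levi factors $M,L$.

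\section{Preliminaries}\label{sec:prelim}

\subsection{Gelfand--Graev representations}
We use the following results.
\begin{itemize}
\item[(A1)] The functor $i_P^G$ is left adjoint to $r^G_{\overline P}$ and preserves finite generation. The Bernstein centre acts on a finitely generated representation through a finitely generated $\oo$-algebra, over which the representation is admissible \cite{DHKM2}.
\item[(A2)] The representation $\cW_G$ is projective, its summands of bounded depth are finitely generated, and $r_P^G\cW_G\cong r_{\overline P}^G\cW_G\cong\cW_M$. See \cite{BH} and \cite[\S5]{DHKM3}.
\item[(A3)] The ring $E_{G,\CC}$ is the product of the Bernstein centres of the generic blocks \cite{BH}.
\item[(A4)] Let $\rho$ be an irreducible representation of $M$ over $\Lambda\in\{k,\CC\}$. Let $\chi$ be the universal unramified character of $M$, with values in an algebraic closure of $\Lambda(M/M^1)$. Then $i_P^G(\rho\chi)$ is irreducible \cite[Theorem 5.1]{Da}.
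\end{itemize}
We take $r_P^G\cW_G$ as our model of $\cW_M$, so that the identifications $r_P^G\cW_G=\cW_M$ are transitive. The representation $\Pi_P$ is projective and $\VV(\Pi_P)=E_M$. The ring $E_M$ is torsion-free, hence commutative by (A3). The Jacquet functor gives a homomorphism $\res_M:E_G\to E_M$.

\subsection{Stacks of Langlands parameters}
For a smooth $W_F$-stable subgroup $H\subset\hG$, let $X_H=[\widetilde X_H/H]$ be the derived stack of parameters with values in $H\rtimes W_F$ \cite{DHKM1,Zh1,FS}. We write $X_M,X_P$ for $X_{\hM},X_{\hP}$. The stack $X_H$ is quasi-smooth, with tangent complex $R\Gamma(W_F,\mathfrak h)[1]$. If $s$ lifts a generator of tame inertia, $R\Gamma(W_F,V)$ is the total complex of
\begin{equation}\label{eq:square}
\begin{tikzcd}
V^{P_F}\arrow{r}{1-s}\arrow{d}[swap]{1-\Fr^{-1}}&V^{P_F}\arrow{d}{1-\Fr^{-1}(1+s+\dots+s^{q-1})}\\
V^{P_F}\arrow{r}{1-s}&V^{P_F}.
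\end{tikzcd}
\end{equation}
So the tangent complex has rank zero and trivial determinant, and the dualizing complex of $X_H$ is $\CO_{X_H}$. The map $\pi_P$ is proper and $r_P$ is quasi-smooth. The stack $X_M$ is classical and flat over $\oo$. We also use the following.
\begin{itemize}
\item[(S1)] If $\ell\nmid|\pi_1(\hG)_{\mathrm{tors}}|$, then $R\Gamma(X_M,\CO)=B_M$, compatibly with base change. Moreover $B_M$ is generated by the functions $\phi\mapsto f(\phi(w_1),\dots,\phi(w_n))$, with $f$ invariant under conjugation and the $w_i$ in the subgroup generated by $P_F$, $s$ and $\Fr$ \cite[Theorem VIII.3.6]{FS}.
\item[(S2)] For a $W_F$-stable reductive subgroup $H\subset\hG$, the map $X_H\to X_G$ is finite on coarse moduli spaces \cite{DHKM2}. In particular $\res_M:B_G\to B_M$ is finite.
\item[(S3)] The ring $B_{G,\CC}$ is a product over the inertial classes of pairs $(M,\phi)$, with $\phi$ a supercuspidal parameter for $M$. The factor for $(M,\phi)$ is the ring of functions on the set of unramified twists of $\phi$ that are invariant under the stabilizer of this set in $W(G,M)$ \cite[\S6]{DHKM1}.
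\end{itemize}
Here \emph{supercuspidal} means discrete with trivial monodromy. Whenever we work over $\oo$ or $k$, we assume $\ell\nmid|\pi_1(\hG)_{\mathrm{tors}}|$.

The stack $X_G$ is a union of quasi-compact open and closed substacks, and $\cW_G$ is a union of finitely generated direct summands. We call these \emph{truncations}. They induce truncations for all Levi subgroups. Statements about $B_M$, $E_M$, $\CS_P$ and $\Pi_P$, including those involving finiteness or extension of scalars, are understood one truncation at a time.

\subsection{Generic supercuspidal correspondences}

\begin{definition}\label{def:Phi}
A \emph{generic supercuspidal correspondence} for $G$ consists of bijections $\Phi_M$, from the generic irreducible supercuspidal complex representations of each standard Levi subgroup $M$ to the conjugacy classes of supercuspidal parameters for $M$, such that:
\begin{enumerate}
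\item[(a)] they commute with unramified twists;
\item[(b)] they commute with Weyl conjugation between standard Levi subgroups;
\item[(c)] if $L$ is a Levi subgroup minimal among those strictly containing $M$, then Harish-Chandra's function $\mu_L(\sigma)$ and $\gamma(0,(\widehat{\mathfrak l}/\widehat{\mathfrak m})\circ\Phi_M(\sigma))$ have the same divisor on each orbit of unramified twists.
\end{enumerate}
\end{definition}

This is a bijective form of \cite[Definition 5.6]{HSX}. By (A3) and (S3), it gives isomorphisms $B_{M,\CC}\cong E_{M,\CC}$ compatible with the maps $\res$. We treat them as identifications.

\begin{definition}\label{def:integral}
We call $\Phi$ \emph{weakly integral} at $\ell$ if $B_M\subset E_M$ for all $M$, and \emph{integral} if $B_M=E_M$ for all $M$.
\end{definition}

If $\Phi$ is weakly integral, then $B_{M,K}=E_{M,K}$. Moreover a truncation of $X_G$ cuts out a summand of $\cW_G$. This summand meets finitely many complex blocks, so it has bounded depth and is a truncation. We always use truncations that match in this way.

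\section{The spectral side}\label{sec:spectral}

\subsection{A geometric lemma for coherent Springer sheaves}
In this subsection the coefficient ring is $\oo$, $k$ or $\CC$.

\begin{lemma}\label{lem:weights}
Let $H=\hM\ltimes N$ be a $W_F$-stable subgroup of $\hG$, with $N$ a product of root groups. Let $\lambda$ be a $W_F$-fixed central cocharacter of $\hM$ with positive weights on $\mathrm{Lie}\,N$, and let $r:X_H\to X_M$ be the projection. Then $R\Gamma(X_H,\CO)=B_M$, and $\RHom(r^*\CE,\CO)=0$ for every perfect complex $\CE$ on $X_M$ with positive $\lambda$-weights.
\end{lemma}
\begin{proof}
The complex $r_*\CO$ is the totalization of the functions on the derived schemes $N^n\times\widetilde X_H$. Conjugation by $\lambda$ extends to an action of the monoid $\mathbb A^1$ on these, in which $0$ acts as the projection to $\widetilde X_{\hM}$. So $r_*\CO$ has weights $\le0$, and its weight zero part is $\CO_{X_M}$. Only weight zero contributes to global sections.
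\end{proof}

In particular $R\Gamma(X_G,\CS_P)=B_M$.

\begin{lemma}\label{lem:local}
Let $i:S\to Z$ be a closed immersion of derived quotient stacks of finite type, and let $\CI$ be the fibre of $\CO_Z\to i_*\CO_S$. Let $\CF$ be a bounded below quasi-coherent complex with $\RHom((i^*\CI)^{\otimes n},i^!\CF)=0$ for all $n\ge1$. Then $R\Gamma(S,i^!\CF)=R\Gamma_S(Z,\CF)$.
\end{lemma}
\begin{proof}
We may assume that $\CF$ is supported on $S$, and must show that $\RHom(\CI,\CF)=0$. The complex $\CF_\infty=\varinjlim\mathcal Hom(\CI^{\otimes n},\CF)$ is bounded below and supported on $S$. The map $i_*\CO_S\otimes\CI\to i_*\CO_S$ is null, so $\mathcal Hom(i_*\CO_S,\CF_\infty)=0$. Looking at the lowest cohomology sheaf, we find $\CF_\infty=0$. On global sections, the fibre of the $n$-th transition map is $\RHom((i^*\CI)^{\otimes n},i^!\CF)$. Hence $\RHom(\CI,\CF)=R\Gamma(Z,\CF_\infty)=0$.
\end{proof}

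Let $w$ run over the minimal length representatives of $W_M\backslash W/W_L$ in the relative Weyl group. Put $M_w=M\cap wLw^{-1}$, which is a standard Levi subgroup.

\begin{prop}\label{prop:bruhat}
The complex $\RHom(\CS_P,\CS_Q)$ is concentrated in degree zero. It has a finite filtration by $B_M\otimes B_L$-submodules whose successive quotients are the rings $B_{M_w}$.
\end{prop}
\begin{proof}
Put $Z=X_P\times_{X_G}X_Q$. The dualizing complex of $X_Q$ is trivial, so duality and base change give
\[
\RHom(\CS_P,\CS_Q)=R\Gamma(Z,\omega_Z).
\]
Stratify $Z$ by the relative position of the two parabolic subgroups. Only $W_F$-stable positions occur, and these are indexed by the elements $w$. The stratum of $w$ is the image of the locally closed immersion $i:X_H\to Z$, where $H=\hP\cap w\widehat Qw^{-1}=\hM_w\ltimes N$. It suffices to show that the cohomology of $\omega_Z$ with supports in this stratum is $B_{M_w}$. We shrink $Z$ so that $i$ is closed, and note that $i^!\omega_Z=\CO$.

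Choose $W_F$-fixed cocharacters $\lambda_P,\lambda_Q$ defining $\hP,\widehat Q$, and put $\lambda=\lambda_P+w\lambda_Q$. It is central in $\hM_w$. It has positive weights on $\mathrm{Lie}\,N$ and negative weights on $\mathfrak n_w=\hg/(\widehat{\mathfrak p}+w\widehat{\mathfrak q})$. The cotangent complex $\mathbb L_i$ is dual to $R\Gamma(W_F,\mathfrak n_w)[-1]$. Filtering $\mathfrak n_w$ by weights, we see that $\mathbb L_i$ is a finite extension of complexes $r^*\CE$ with $\CE$ perfect of positive weights. The same then holds for its derived symmetric powers of positive degree, and for their tensor products.

By Quillen \cite{Qu}, $i^*i_*\CO=\CO\oplus i^*\CI[1]$ has a descending filtration whose $m$-th step lies in degrees $\le-m$ and whose graded pieces are the $\mathrm{Sym}^m\,\mathbb L_i$. Since $\CO_{X_H}$ is bounded, Lemma \ref{lem:weights} gives $\RHom((i^*\CI)^{\otimes n},\CO)=0$ for $n\geq1$. By Lemma \ref{lem:local}, the cohomology with supports is $R\Gamma(X_H,\CO)=B_{M_w}$.
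\end{proof}

\subsection{Faithfulness of global sections}

\begin{prop}\label{prop:spec-faithful}
Over $k$ or $\CC$, a morphism $f:\CS_P\to\CS_Q$ with $\Gamma(f)=0$ is zero.
\end{prop}
\begin{proof}
Twisting by the unramified cocycles $\Fr\mapsto\lambda_P(t)$ grades $B_{M'}$, for every Levi subgroup $M'\subset M$. Choose a Weyl module $V$ of $W_F$-fixed highest weight whose highest weight line $V_0$ gives a closed immersion $\hG/\hP\hookrightarrow\mathbb P(V)$. Let $a\in B_M^\times$ be the eigenvalue of $\Fr$ on $V_0$. Let $D_P\in B_M$ be the product of $\det(1-a^{-1}\Fr\mid V/V_0)$ and the determinants of the two vertical arrows of \eqref{eq:square} for the representation $\mathrm{Lie}\,\widehat U_P$. Then $D_P$ is $1$ plus terms of negative degree, so it is a nonzerodivisor in each $B_{M'}$. By Proposition \ref{prop:bruhat}, both $D_P$ and $D_Q$ act injectively on $\Hom(\CS_P,\CS_Q)$.

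Where $D_P$ is invertible, the graded pieces of $\mathrm{Lie}\,\widehat U_P$ have no $W_F$-cohomology. Thus $X_P[1/D_P]=X_M[1/D_P]$, which is classical. On this locus $V_0=\ker(\Fr-a)$, so the reduction to $\hP$ is determined by the point of $X_G$ and the value of $a$. The proper map
\[
X_P[1/D_P]\longrightarrow X_G\times\Spec B_M[1/D_P]
\]
is therefore a monomorphism, hence a closed immersion. So $\CS_P[1/D_P]$ is a sheaf in degree zero, generated by its global sections. By coherence, a power of $D_P$ kills $\mathcal H^j(\CS_P)$ for $j\ne0$, and also the cokernel of $\CO\otimes B_M\to\mathcal H^0(\CS_P)$.

Let $g$ be the composite of $f$ with the map from $\CS_Q$ to the sheaf $\CF=\CS_Q[1/D_Q]$. The kernel of $\Hom(\CS_P,\CF)\to\Hom(\mathcal H^0(\CS_P),\CF)$ is a quotient of $\Hom(\tau^{>0}\CS_P,\CF)$, so it is killed by a power of $D_P$. The image of $g$ vanishes on global sections, so it too is killed by a power of $D_P$. Hence $gD_P^n=0$ for some $n$, and $D_Q^mfD_P^n=0$ for some $m$. It follows that $f=0$.
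\end{proof}

\section{The automorphic side}\label{sec:aut}

\begin{prop}\label{prop:aut}\
\begin{enumerate}
\item The $E_M\otimes E_L$-module $\Hom(\Pi_P,\Pi_Q)$ has a finite filtration with successive quotients $E_{M_w}$.
\item Over $k$ or $\CC$, a morphism $f:\Pi_P\to\Pi_Q$ with $\VV(f)=0$ is zero.
\end{enumerate}
\end{prop}
\begin{proof}
(1) By (A1) this module is $\Hom_M(\cW_M,r^G_{\overline P}\,i_Q^G\cW_L)$. The geometric lemma and (A2) filter $r^G_{\overline P}\,i_Q^G\cW_L$ by representations parabolically induced from the $\cW_{M_w}$. Here we use that conjugation between standard Levi subgroups by Tits representatives preserves pinnings, hence Whittaker data. Now apply projectivity of $\cW_M$ and Frobenius reciprocity.

(2) Let $N$ be the cokernel of the evaluation map $\cW_G\otimes E_M\to\Pi_P$. Then $\VV(N)=0$, and $f$ factors through $N$. Suppose that $f\ne0$, and let $\mathfrak p\subset E_M$ be an associated prime of the module $fE_M$. It contains the annihilator of $N$. By (A1), $N$ is finitely generated and admissible over $E_M$, so it has nonzero fibre at every point of $\Spec E_M/\mathfrak p$.

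By (1), $\mathfrak p$ is associated to some $E_{M_w}$. The torus of unramified characters of $M$ acts compatibly on $E_M$ and $E_{M_w}$, so it preserves $\mathfrak p$. Choose a closed point of $\Spec E_M/\mathfrak p$, and let $\tau$ be the fibre of $\cW_M$ there. It has finite length. Twisting the point by the character $\chi$ of (A4), we find an irreducible quotient $\pi$ of $i_P^G(\tau\chi)$ with $\VV(\pi)=0$.

By (A4), $\pi=i_P^G(\rho\chi)$ for a constituent $\rho$ of $\tau$, so there is a nonzero map $r_P^Gi_P^G(\tau\chi)\to\rho\chi$. Among the terms of the geometric lemma, only on $\tau\chi$ does the split centre of $M$ act with eigenvalues equal to $\chi$ times constants. Hence $\rho$ is a quotient of $\tau$, and so of $\cW_M$. But then $\VV(\pi)=\Hom_M(\cW_M,\rho\chi)\neq0$, a contradiction.
\end{proof}

Let $\CA_{PQ}\subset\Hom_{E_G}(E_M,E_L)$ be the image of $\Hom(\Pi_P,\Pi_Q)$ under $\VV$. Let $\CB_{PQ}\subset\Hom_{B_G}(B_M,B_L)$ be the image of $\Hom(\CS_P,\CS_Q)$ under $\Gamma$.

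\begin{cor}\label{cor:sat}
We have $\Hom(\Pi_P,\Pi_Q)\cong\CA_{PQ}$ and $\Hom(\CS_P,\CS_Q)\cong\CB_{PQ}$, and
\[
\CA_{PQ}=\{h\in\CA_{PQ,K}:h(E_M)\subset E_L\},\qquad \CB_{PQ}=\{h\in\CB_{PQ,K}:h(B_M)\subset B_L\}.
\]
\end{cor}
\begin{proof}
Both spaces of morphisms are torsion-free and commute with base change to $k$ and to $\CC$. Faithfulness over $\CC$ gives the isomorphisms. Faithfulness over $k$ says that a morphism is divisible by $\varpi$ whenever the operator it induces is.
\end{proof}

\section{Comparison over the complex numbers}\label{sec:complex}

\begin{prop}\label{prop:complex}
If $G$ has a generic supercuspidal correspondence, then $\CA_{PQ,\CC}=\CB_{PQ,\CC}$.
\end{prop}
\begin{proof}
We work over $\CC$, and over one factor $Z$ of $B_G$, which is a normal domain. By Propositions \ref{prop:bruhat} and \ref{prop:aut}, both modules are Cohen--Macaulay of maximal dimension over $Z$, hence reflexive. It suffices to compare their completions at closed points $x$ outside a subset of codimension two. Both modules are stable under $B_M\otimes B_L$, so we are free to rescale the generators of $\VV(\Pi_P)$ and $\Gamma(\CS_P)$ by units.

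\emph{Reduction to rank one.} Represent $x$ by a pair $(M_0,\sigma)$, with parameter $\phi$. For $L'$ minimally containing $M_0$, the zeros and poles of $\mu_{L'}$ lie on finitely many orbits of the unramified characters of $L'$. An element of $W(G,M_0)$ that fixes a divisor pointwise is a reflection lying in such an $L'$, and the divisor is again such an orbit. Orbits for distinct $L'$ meet in codimension two. So we may assume that there is a Levi subgroup $L_0$, equal to $M_0$ or minimally containing it, with two properties. It contains the stabilizer of $\sigma$ in $W(G,M_0)$, and $\mu_{L'}(\sigma)\ne0,\infty$ for $L'\neq L_0$.

Put $S=Z_{\hG}(\phi)$, and let $\mathfrak v\subset\hg$ be the space of monodromy operators for $\phi$. Frobenius cannot have both $1$ and $q$ as eigenvalues on $\widehat{\mathfrak l'}/\widehat{\mathfrak m}_0$, since the eigenvalue $1$ forces all eigenvalues to have absolute value $1$. By (c), the order of the zero of $\mu_{L'}$ at $\sigma$ is therefore $\dim(\widehat{\mathfrak l'}/\widehat{\mathfrak m}_0)^\phi$, and the order of its pole is $\dim(\mathfrak v\cap\widehat{\mathfrak l'})$. Together with (b), this gives $S\subset\widehat L_0$ and $\mathfrak v\subset\widehat{\mathfrak l}_0$.

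After completion, $\Pi_P$ and $\CS_P$ split into summands $\Pi_y$ and $\CS_y$, indexed by the points $y$ of $\Spec B_M$ above $x$. Each $y$ comes from a conjugate $P'=M'U'$ of $P$ with $M'\supset M_0$. Luna's slice theorem, applied to Weil--Deligne parameters with Frobenius $\exp(\xi)\phi(\Fr)$, identifies the completion of $X_G$ over $x$ with that of
\begin{equation}\label{eq:slice}
\big[\{(\xi,N)\in\mathfrak s\times\mathfrak v:[\xi,N]=0\}/S\big].
\end{equation}
The part of $X_P$ over $y$ is the derived stack obtained by intersecting $S$, $\mathfrak s$ and $\mathfrak v$ with $\hP'$ and its Lie algebra. These descriptions involve only $L_0$ and $P'\cap L_0$.

On the automorphic side, induction from $L_0$ is fully faithful on the completed categories, by the geometric lemma and the condition on the stabilizer. The intertwining operators for roots outside $L_0$ are invertible at $\sigma$. So the induction of the formal family of twists of $\sigma$ along a parabolic subgroup depends only on the intersection of that subgroup with $L_0$. These inductions generate, so induction from $L_0$ is an equivalence. It takes $\cW_{L_0}$ to $\cW_G$, by Frobenius reciprocity. The same applies to $M'\cap L_0\subset M'$. Hence $\Pi_y$ corresponds to the object attached to $P'\cap L_0$, and we may assume $G=L_0$.

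\emph{Rank one.} If $G=M_0$ there is nothing to prove. Otherwise the objects to compare are $\cW=\cW_G$ with $\CO$, and $\Pi_y$ with $\CS_y$ for $M'=M_0$. Write $Z$ and $R$ for the completed local rings at $x$ and $y$. The object $\cW$ is the projective cover of the generic constituent of $i_{P'}^G\sigma$. By Harish-Chandra and Silberger \cite{Si}, the zeros of $\mu_G$ are double and occur at points with nontrivial stabilizer, and its poles are simple and occur at points with trivial stabilizer. There are four cases.

(i) \emph{The stabilizer is trivial and $\mu_G(\sigma)\neq\infty$.} Then $i_{P'}^G\sigma$ is irreducible, $S\subset\hM_0$ and $\mathfrak v=0$. So $R=Z$, $\Pi_y\cong\cW$ and $\CS_y\cong\CO$.

(ii) \emph{$\mu_G(\sigma)=0$.} Again $i_{P'}^G\sigma$ is irreducible, so $\Pi_y\cong\cW\otimes_ZR$. Here $\mathfrak v=0$, the group $S^\circ$ has semisimple rank one, and $S=S^\circ(S\cap\hM_0)$. So $\pi_P$ is Grothendieck's simultaneous resolution of $\mathfrak s$, and $\CS_y\cong\CO\otimes_ZR$.

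(iii) \emph{The stabilizer has order two and $\mu_G(\sigma)\ne0$.} Then $i_{P'}^G\sigma$ is a sum of two inequivalent irreducible representations. The intertwining operator is regular, and can be normalized to an $R$-semilinear involution of $\Pi_y$ with fixed part $\cW$. By the geometric lemma $\End(\Pi_y)=R\rtimes\ZZ/2$. On the spectral side $\pi_P$ is the \'etale double cover $[\mathfrak s/(S\cap\hM_0)]\to[\mathfrak s/S]$. So $\End(\CS_y)=R\rtimes\ZZ/2$, and the fixed part of the involution is $\CO$.

(iv) \emph{$\mu_G(\sigma)=\infty$.} Then $R=Z$. Let $t\in Z$ define the polar divisor, and let $P'$ be the parabolic subgroup for which $\sigma$ is positive. The generic constituent of $i_{P'}^G\sigma$ is its essentially square-integrable subrepresentation \cite[Theorem 8.1]{Sh}. So the object attached to $\overline{P'}$ is $\cW$. The morphisms between it and the object attached to $P'$ are generated by the two intertwining operators, whose composite is $\mu_G^{-1}\in tZ^\times$. On the spectral side $\mathfrak v$ is a line, and \eqref{eq:slice} is $[\{tN=0\}/S]$. With our normalization of reciprocity, $\mathfrak v$ lies in the parabolic subalgebra opposite to $\widehat{\mathfrak p}'$. So the sheaves attached to $\overline{P'}$ and $P'$ are $\CO$ and $\CO/N$. The morphisms between them are generated by the projection and by multiplication by $t$.

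In each case the two sides induce the same operators.
\end{proof}

\section{Cuspidal functions on the stack of parameters}\label{sec:cusp}

In this section and the next, $G$ is a classical group and $\ell\nmid2p$. We exclude split $\SO_2=\GL_1$, so that $G$ has compact centre and $Z(\hG)^{W_F}$ is finite.

\subsection{Reduction to unipotent parameters}
Consider a product $H=\prod H_i$ of split general linear, symplectic and special orthogonal groups over $\oo$. Suppose given a pinned automorphism $\theta=(\theta_i)$ with $\theta^2=1$, and integers $f_i\ge1$. Put $\varphi(u)=(\theta_i(u_i)^{q^{f_i}})_i$. Let $R$ be the local ring of $\oo[H]^H$ at the identity of the special fibre, and put
\[
\CF=R/(x-\varphi^*x:x\in R).
\]
The fixed locus of $\varphi$ in $H/\!/H$ is covered by the kernels of the isogenies $w\varphi-1$ of a maximal torus. It is therefore finite over $\oo$, and $\Spec\CF$ is one of its connected components. Let $Y$ be the scheme of pairs $(g,u)\in H\times H$ with $gug^{-1}=\varphi(u)$ and $u$ above $\Spec\CF$. The group $H$ acts by $h(g,u)=(\theta(h)gh^{-1},huh^{-1})$.

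\begin{lemma}\label{lem:clifford}
The stack $X_G$ is a disjoint union of stacks $[Y/H^+]$, with $Y$ as above. Here $H^+$ is an extension of a finite $2$-group $\Delta$ by $H$, and acts on $u$ by conjugation. If the complex parameter $\phi$ corresponds to $(g,u)$, then
\begin{equation}\label{eq:L}
\det(1-t\,\Fr\mid\hg^{\phi(I_F)})=\prod\nolimits_i\det(1-t^{f_i}\,\theta_i\mathrm{Ad}(g_i)\mid\mathfrak h_i^{u_i}).
\end{equation}
\end{lemma}
\begin{proof}
Let $F'$ be the quadratic field defining $G$ if $G$ is unitary, and $F'=F$ otherwise. A parameter is a representation $V$ of $W_{F'}$ with a self-duality of prescribed sign, conjugate if $F'\ne F$ \cite[\S8]{GGP}. If $\hG$ is orthogonal, the determinant is also prescribed and $V$ is oriented.

Let $I'$ be the kernel of $I_{F'}\to\ZZ_\ell(1)$. We use Clifford theory as in \cite[\S2.4.4]{CHT} and \cite{Bo}. An irreducible representation $\tau$ of $I'$ over $k$ lifts uniquely to $\oo$. The lift extends to a representation $\widetilde\tau$ of its stabilizer $W_{F'_\tau}$. On inertia the extension is unique if its determinant is required to have order prime to $\ell$. Every $V$ is functorially
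\[
\bigoplus\nolimits_\tau\mathrm{Ind}_{W_{F'_\tau}}^{W_{F'}}(\widetilde\tau\otimes V_\tau),
\]
where $\tau$ runs over the $W_{F'}$-orbits and $V_\tau$ is an arbitrary representation of $W_{F'_\tau}/I'\cong\ZZ_\ell\rtimes\ZZ$.

The duality permutes the orbits. Two exchanged orbits contribute a single $V_\tau$ with no further structure, so a general linear factor with $\theta_i=1$. For a fixed orbit choose $c\in W_F$ with ${}^c\tau\cong\tau^\vee$, lying outside $W_{F'}$ if $F'\ne F$. Put $W_{F_\tau}=\langle W_{F'_\tau},c\rangle$. By the uniqueness above, ${}^c\widetilde\tau^\vee$ is an unramified twist of $\widetilde\tau$. Units of $\oo$ are squares, so after twisting we have ${}^c\widetilde\tau^\vee\cong\widetilde\tau$. The duality on $V$ then amounts to a self-duality of $V_\tau$ relative to $F'_\tau/F_\tau$, of a determined sign.

If $F'_\tau/F_\tau$ is unramified quadratic, we get a parameter for an unramified unitary group, so a general linear factor with $\theta_i\neq1$. If $F'_\tau=F_\tau$, we get an orthogonal or symplectic representation. The same holds if $F'_\tau/F_\tau$ is ramified: as $\ell$ is odd, $c$ can be chosen to centralize $W_{F'_\tau}/I'$, with $c^2\in I'$.

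In each factor write Frobenius as $\theta_ig_i$, and let $u_i$ be the image of a generator of $\ZZ_\ell$. Separate the orthogonal factors according to the determinant of Frobenius. Prescribing $\det V$ selects some of the resulting pieces, and the orientation replaces the automorphism group by a subgroup of index at most two. This gives the decomposition. Finally, the invariants in $\hg$ of the kernel of $I_F\to\ZZ_\ell(1)$ are the sum of the representations induced from the $\mathfrak h_i$. So \eqref{eq:L} is the inductivity of $L$-factors.
\end{proof}

Fix one piece $[Y/H^+]$, put $B=\oo[Y]^{H^+}$, and let
\[
C=\ker\Big(B_k\longrightarrow\prod\nolimits_{M\ne G}B_{M,k}\Big).
\]

\begin{prop}\label{prop:cusp}\
\begin{enumerate}
\item The space $C$ is finite-dimensional, and its socle as a $B$-module has dimension at most one.
\item Let $\phi$ be a supercuspidal parameter on this piece, $e_\phi\in B_\CC$ its idempotent, and $j_\phi=\det(1-q\Fr\mid\hg^{\phi(I_F)})$. Then $j_\phi e_\phi\in B\otimes\bar\oo$.
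\end{enumerate}
\end{prop}

\subsection{Tilting modules and top coefficients}
We work over $k$, and refer to \cite[II.4, II.E]{Ja} for good filtrations and the indecomposable tilting modules $T(\lambda)$ of $H$. Fix a positive definite integral form on the weight lattice, invariant under $\theta$ and the Weyl group. A dominant weight $\lambda$ gives the cocharacter $\lambda^\vee=(\lambda,-)$, with centralizer $H_\lambda$. Let $R_\lambda$ be the local ring of $k[H_\lambda]^{H_\lambda}$ at the identity, and put $A=k[H]\otimes_{k[H]^H}R_0$.

Let $\mathcal T$ be the category of tilting modules with morphism spaces $(\Hom_k(V,V')\otimes A)^H$. We view morphisms as equivariant functions of $u\in H$. The \emph{size} of a module is the largest norm of its weights. An endomorphism $a$ of $T(\lambda)$, evaluated on $H_\lambda$, preserves the highest weight line. It acts there by an element $\tp(a)\in R_\lambda$.

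\begin{lemma}\label{lem:top}
Let $\|\mu\|=\|\lambda\|>0$, and let $a:T(\mu)\to T(\lambda)$ be a morphism in $\mathcal T$. If $\mu\ne\lambda$, or if $\mu=\lambda$ and $\tp(a)=0$, then $a$ factors through an object of size less than $\|\lambda\|$. Moreover $\tp:\End_{\mathcal T}(T(\lambda))\to R_\lambda$ is surjective.
\end{lemma}
\begin{proof}
The Cayley transform identifies $A$ with a localization of $k[\mathfrak h]$. So it suffices to prove the lemma for the vector bundles $V\otimes\CO$ on $[\mathfrak h/H]$. As $\ell$ is good, $k[\mathfrak h]$ and $k[\mathfrak h_\lambda]$ have good filtrations. Hence there are no higher Ext groups between tilting bundles, and their bounded homotopy category embeds in the derived category. Let $\mathcal D$ be its part formed by complexes of tilting bundles of size less than $\|\lambda\|$. It contains $V\otimes\CO$ for every module $V$ of size less than $\|\lambda\|$.

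Let $J$ be the parabolic subgroup on whose Lie algebra $\lambda^\vee$ has weights $\le0$. Let $\CE$ be the pushforward of the line bundle $\lambda$ along $[\mathfrak j/J]\to[\mathfrak h/H]$. Suppose that $V$ has size at most $\|\lambda\|$. Then $\lambda^\vee$ has nonnegative weights on $V^*\otimes\lambda$, on $k[\mathfrak j]$, and on the functions on the unipotent radical of $J$. Only weight zero contributes to cohomology, so
\begin{equation}\label{eq:top}
\RHom(V\otimes\CO,\CE)=R\Gamma(J,V^*\otimes\lambda\otimes k[\mathfrak j])=(V_\lambda)^*\otimes k[\mathfrak h_\lambda]^{H_\lambda}.
\end{equation}
In particular $\RHom(\mathcal D,\CE)=0$. The element $1$ gives a map $e:T(\lambda)\otimes\CO\to\CE$, and $e\circ a$ corresponds to $\tp(a)$.

We claim that the fibre $\CK$ of $e$ lies in $\mathcal D$. The Koszul complex filters $\CE$ by shifts of the complexes $R\mathrm{Ind}_J^H(\lambda\otimes\bigwedge^i(\mathfrak h/\mathfrak j)^*)\otimes\CO$. For $i=0$ we get the dual Weyl module $\nabla(\lambda)$, and the kernel of $T(\lambda)\to\nabla(\lambda)$ has smaller size. For $i>0$ the inducing weights are $\lambda-\beta$, where $\beta$ is a sum of distinct positive roots with $(\beta,\lambda)>0$. By strong linkage \cite[II.6.13]{Ja}, the highest weight $\nu$ of a composition factor satisfies
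\[
\nu+\rho\ \le\ w\lambda+w(\rho-\beta)\ \le\ \lambda+\rho
\]
for some $w$. Equality throughout would give $w\lambda=\lambda$ and $\beta=\rho-w^{-1}\rho$, whence $(\beta,\lambda)=0$. So $\nu<\lambda$, which proves the claim.

Under either hypothesis on $a$ we have $e\circ a=0$, by \eqref{eq:top}. So $a$ factors through $\CK$, hence through its term $\CK^0$.

For surjectivity, represent $\CE$ by the cone of $\CK\to T(\lambda)\otimes\CO$. Its term in degree zero is $(T(\lambda)\otimes\CO)\oplus\CK^1$, and its other terms lie in $\mathcal D$. The map to $\CE$ from the naive truncation $\sigma_{\ge1}\CE$ vanishes. So $\CE$ is a retract of $\sigma_{\le0}\CE$, and every map $T(\lambda)\otimes\CO\to\CE$ factors through one fixed map $\CE^0\to\CE$. That map kills $\CK^1$, and on the other summand it is some $v\in k[\mathfrak h_\lambda]^{H_\lambda}$. Thus $k[\mathfrak h_\lambda]^{H_\lambda}=v\cdot\mathrm{im}(\tp)$. Hence $v$ is a unit and $\tp$ is onto.
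\end{proof}

\subsection{Proof of Proposition \ref{prop:cusp}}
\emph{Step 1: test points.} Let $\lambda$ be dominant and $\theta$-fixed. Put $\CF_\lambda=R_\lambda/(x-\varphi^*x:x\in R_\lambda)$, an Artinian local ring. Since $\ell$ is odd, $\mathfrak h_\lambda$ has a Kostant section, and the action map from its product with $H_\lambda$ to the regular locus is smooth and surjective \cite[\S3]{Ri}. So there is a regular element $u_\lambda\in H_\lambda(\CF_\lambda)$ with the tautological invariants. The element $\varphi(u_\lambda)$ is regular and has the same invariants. It therefore equals $g_\lambda u_\lambda g_\lambda^{-1}$ for some $g_\lambda\in H_\lambda(\CF_\lambda)$. We obtain a point
\[
y_\lambda=(\lambda^\vee(t)g_\lambda,u_\lambda)\in Y(\CF_\lambda[t^{\pm1}]).
\]
The point $y_0$ shows that $\CF_k\to k[Y]^H$ is injective. For $\lambda\ne0$ the parameter $y_\lambda$ is centralized by $\lambda^\vee$, so it factors through a proper Levi subgroup of the $L$-group. Hence every $f\in C$ vanishes at $y_\lambda$.

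\emph{Step 2: $C\subset\CF_k$.} Let $V^\theta$ denote the twist of a module $V$ by $\theta$. A morphism $a:V^\theta\to V$ in $\mathcal T$ gives the invariant function $f_a(g,u)=\tr(a(u)g\mid V)$. By (S1), applied to the unramified groups dual to the $H_i$, every $f\in B_k$ is the restriction of an element of $(k[H]\otimes A)^H$. This space is spanned by the $f_a$. Indeed $k[H]$ is filtered by the modules $\nabla(\lambda)\otimes\nabla(-w_0\lambda)$, and the matrix coefficients of $T(\lambda)$ map onto these with kernels having good filtrations.

A morphism $b:V\to V'$ gives a morphism $\varphi^*b:V^\theta\to V'^\theta$, and on $Y$ we have $g\,b(u)=(\varphi^*b)(u)\,g$. So for $c:V'^\theta\to V$,
\begin{equation}\label{eq:cyclic}
f_{b\circ c}=f_{c\circ\varphi^*b}\quad\text{on }Y.
\end{equation}
In particular, if $a$ factors through $V$, then $f_a$ is a function attached to $V$.

Write $f\in C$ as a finite sum $\sum_\mu f_{a_\mu}$, with $a_\mu:T(\mu)^\theta\to T(\mu)$, in such a way that $r=\max\|\mu\|$ is minimal. Suppose that $r>0$, and let $\|\lambda\|=r$. If $\theta\lambda\ne\lambda$, then Lemma \ref{lem:top} rewrites $f_{a_\lambda}$ using modules of smaller size.

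If $\theta\lambda=\lambda$, identify $T(\lambda)^\theta$ with $T(\lambda)$. The coefficient of $t^{(\lambda,\lambda)}$ in $f(y_\lambda)=0$ is $\lambda(g_\lambda)\,\tp(a_\lambda)(u_\lambda)$. Hence $\tp(a_\lambda)=\sum_j z_j(x_j-\varphi^*x_j)$ with $x_j,z_j\in R_\lambda$. By Lemma \ref{lem:top}, $x_j$ and $z_j$ lift to endomorphisms $b_j$ and $c_j$. The morphism
\[
a_\lambda-\sum\nolimits_j(b_j\circ c_j-c_j\circ\varphi^*b_j)
\]
has top coefficient zero, and by \eqref{eq:cyclic} it defines the same function as $a_\lambda$. So again $f_{a_\lambda}$ can be rewritten in smaller size. This contradicts minimality. Thus $r=0$, which means that $f\in\CF_k$.

\emph{Step 3: the socle.} The ring $R$ is a localization of a polynomial ring $\oo[x_1,\dots,x_m]$. Its finite quotient $\CF$ is defined by the $m$ equations $x_i-\varphi^*x_i$. So $\CF$ is a flat complete intersection, and $\CF_k$ is Gorenstein.

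Let $z$ be an $\bar\oo$-point of $\CF$ at which the Jacobian $j(z)=\det(1-d\varphi)$ is nonzero. Write $x_i-\varphi^*x_i=\sum_ja_{ij}(x_j-x_j(z))$. Then $\det(a_{ij})$ kills the ideal of $z$ and takes the value $j(z)$ at $z$. So the idempotent $e_z$ of $z$ satisfies
\begin{equation}\label{eq:jac}
j(z)\,e_z\in\CF\otimes\bar\oo.
\end{equation}
At $z=1$ the eigenvalues of $d\varphi$ are positive powers of $q$, up to sign, so $j(1)\neq0$. The ideal $\CF\cap Ke_1$ is then saturated of rank one, and $\Delta$ acts trivially on it. Its reduction is the socle of $\CF_k$. Since $|\Delta|$ is prime to $\ell$, the algebra $\CF_k$ has a $\Delta$-invariant Frobenius form, which remains nondegenerate on $\CF_k^\Delta$. So the local ring $\CF_k^\Delta$ has a one-dimensional socle. By Step 2, each nonzero $B$-submodule of $C$ is an ideal of $\CF_k^\Delta$, and therefore contains this line. This proves (1).

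\emph{Step 4: supercuspidal points.} Let $\phi=(g,u)$ be supercuspidal. It has finite image, and $\hg^{\phi(I_F)}$ is the Lie algebra of a torus \cite[Lemma 4.2]{HSX}. So $u$ is regular semisimple. Its order is a power of $\ell$, hence odd, so its centralizer in $H$ is a maximal torus $T$. The map $T\to H/\!/H$ is thus \'etale at $u$ over $\CC$. If $z$ is the image of $u$, it follows that
\[
j(z)=\prod\nolimits_i\det\big(1-q^{f_i}(\theta_i\mathrm{Ad}(g_i))^{-1}\mid\mathfrak t_i\big)=j_\phi.
\]
The last equality is \eqref{eq:L}, since the eigenvalues of an automorphism of finite order of a torus are closed under inversion. Every complex point of $Y$ above $z$ is conjugate to some $(gt,u)$ with $t\in T$. These are all conjugate, because Frobenius has no nonzero fixed vector in $\mathfrak t$. So $e_\phi$ is the sum of the distinct $\Delta$-conjugates of $e_z$, and (2) follows from \eqref{eq:jac}. \qed

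\section{Proof of Theorem \ref{thm:D}}\label{sec:D}

\subsection{Traces and duality}
Give $G(F)$ a Haar measure in which open pro-$p$ subgroups have volume a power of $p$. Write $d(\sigma)$ for the formal degree, and $N^\vee=\Hom_\oo(N,K/\oo)$. A smooth $\oo[G]$-module is \emph{cuspidal} if all its proper Jacquet modules vanish.

\begin{lemma}\label{lem:dual}
Let $\mathcal P$ be a finitely generated projective smooth $\oo[G]$-module.
\begin{enumerate}
\item If $V$ is cuspidal, then $\Hom_G(V,\mathcal P\otimes K/\oo)\cong\Hom_G(\mathcal P,V)^\vee$.
\item There is an $\oo$-linear map $\tr:\End_G(\mathcal P)\to\oo$ whose complexification sends the projector attached to a supercuspidal $\sigma$ to $d(\sigma)\dim\Hom_G(\mathcal P,\sigma)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The module $\mathcal P$ is cut out of $(\mathrm{ind}_J^G\oo)^n$ by an idempotent matrix over the Hecke algebra of an open pro-$p$ subgroup $J$. The centre is compact, so the matrix coefficients of $V$ have compact support. Hence
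\[
\Hom_G(V,\mathrm{ind}_J^G(K/\oo))=\Hom_G(V,\mathrm{Ind}_J^G(K/\oo))=(V^J)^\vee,
\]
compatibly with the Hecke algebra. Applying the idempotent gives (1). For (2), view an endomorphism as a matrix $(f_{ij})$ of functions on $G(F)$ and take $\sum_if_{ii}(1)$. The stated value follows from the Plancherel formula.
\end{proof}

The formal degree conjecture is known for classical groups \cite{ILM,BP1,BP2}. For a generic supercuspidal $\sigma$ with parameter $\phi$, it gives
\[
d(\sigma)=\frac{1}{|Z_{\hG}(\phi)|}\cdot\frac{\det(1-\Fr^{-1}\mid\hg^{\phi(I_F)})}{\det(1-q^{-1}\Fr^{-1}\mid\hg^{\phi(I_F)})}
\]
up to a power of $\sqrt p$, which comes from the measure and the $\epsilon$-factor. Here $Z_{\hG}(\phi)$ is a $2$-group. The numerator is the number of Frobenius-fixed points of the torus $Z_{\hG}(\phi(I_F))^\circ$, so it is a power of $2$ as well. The denominator is $j_\phi$, up to sign and a power of $q$. Therefore
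\begin{equation}\label{eq:fdeg}
d(\sigma)\,j_\phi\in\bar\oo^\times.
\end{equation}

\subsection{The induction}
By Proposition \ref{prop:classical}, the local Langlands correspondence is a weakly integral generic supercuspidal correspondence. A proper Levi subgroup is a product of general linear groups and a smaller classical group. Both $B_M$ and $E_M$ turn products into tensor products. By \cite{HM} and induction on the rank, we may thus assume that $B_M=E_M$ for $M\neq G$.

Truncate to one piece $[Y/H^+]$, and write $B\subset E$ for the two rings and $\cW$ for the summand of $\cW_G$. The quotient $E/B$ is $\varpi$-power torsion, and
\begin{equation}\label{eq:Q}
(E/B)[\varpi]\cong\ker(B_k\to E_k)\subset C.
\end{equation}
We must show that $E/B=0$.

\smallskip
\emph{Case 1: the piece contains a supercuspidal parameter $\phi$.} By Proposition \ref{prop:cusp}, $j_\phi e_\phi$ lies in $B\otimes\bar\oo$. Let $\bar e\in B_k$ be its reduction. It lies in $C$, and $B\bar e=k\bar e$. By Lemma \ref{lem:dual}(2) and \eqref{eq:fdeg}, the trace of $j_\phi e_\phi$ on $\cW$ is a unit. So $\bar e$ has nonzero image in $E_k$. By Proposition \ref{prop:cusp}(1), $\bar e$ spans the socle of $C$. The kernel in \eqref{eq:Q} misses this socle, so it vanishes, and $E=B$.

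\smallskip
\emph{Case 2: the piece contains no supercuspidal parameter.} We first show that $\CA_{PG}=\CB_{PG}$ for $P\ne G$. By Proposition \ref{prop:complex} these modules agree over $K$. Corollary \ref{cor:sat} then gives $\CB_{PG}\subset\CA_{PG}$, and an embedding
\[
\CA_{PG}/\CB_{PG}\hookrightarrow\Hom_B(B_M,E/B).
\]
Both modules are free of rank one over $B_M$, by Propositions \ref{prop:bruhat} and \ref{prop:aut}. So the left side is $B_M/v$ for some $v$ dividing a power of $\varpi$. Its $\varpi$-torsion is finite-dimensional, by (S2) and \eqref{eq:Q}. Hence $B_M/v$ has finite length. On the other hand $\Spec B_{M,k}$ has no isolated points, since unramified twisting moves every point. So every maximal ideal of $B_M$ containing $\varpi$ has height at least two. By Krull's principal ideal theorem, $v$ is a unit.

Let $\mathfrak a$ be the sum of the images of all operators in $\CA_{PG}=\CB_{PG}$, for all $P\ne G$. It is an ideal of both $B$ and $E$. Put
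\[
C_B=\ker\Big(B_K/B\to\prod\nolimits_{M\ne G}B_{M,K}/B_M\Big),
\]
and define $C_E$ in the same way. Since $B_K=E_K$ and $B_M=E_M$, there is an exact sequence
\begin{equation}\label{eq:ses}
0\to E/B\to C_B\to C_E\to0.
\end{equation}

Let $V$ be the quotient of $\cW$ by the images of all maps $\Pi_P\to\cW$ with $P\ne G$. By second adjointness and (A2), it is the largest cuspidal quotient of $\cW$. By projectivity $\Hom_G(\cW,V)=E/\mathfrak a$. The elements of $C_E$ are the maps $\cW\to\cW\otimes K/\oo$ with cuspidal image. So Lemma \ref{lem:dual}(1) gives
\begin{equation}\label{eq:CE}
C_E=\Hom_G(V,\cW\otimes K/\oo)\cong(E/\mathfrak a)^\vee.
\end{equation}
In the present case $V_\CC=0$, so $\mathfrak a$ contains a power of $\varpi$.

The ideal $\mathfrak a$ kills $C_B$. Indeed, suppose that $z\in B_K$ has $\res_M(z)\in B_M$. For $h\in\CB_{PG}$ and $b\in B_M$ we have $z\,h(b)=h(\res_M(z)b)\in B$. Moreover $C_B[\varpi]\cong C$. So $C_B$ has finite length, and by \eqref{eq:ses} and \eqref{eq:CE} so do $E/\mathfrak a$ and $B/\mathfrak a$.

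By Proposition \ref{prop:cusp}(1), the socle of $C_B$ is zero or simple. If it is simple, $C_B$ embeds in the injective hull of a simple module over the Artinian ring $B/\mathfrak a$. Either way $\len C_B\le\len B/\mathfrak a$. Now \eqref{eq:ses} and \eqref{eq:CE} give
\[
\len E/B=\len C_B-\len C_E\le\len B/\mathfrak a-\len E/\mathfrak a=-\len E/B.
\]
Hence $E=B$. \qed

\section{Main results}\label{sec:main}

\subsection{Construction of the functor}
\begin{proof}[Proof of Theorem \ref{thm:C}]
Over $\CC$ we have $\CA_{PQ}=\CB_{PQ}$, by Proposition \ref{prop:complex}. If $\Phi$ is integral, this equality descends to $K$, and then to $\oo$ by Corollary \ref{cor:sat}. In both cases we obtain isomorphisms
\begin{equation}\label{eq:iso}
\Hom(\Pi_P,\Pi_Q)\cong\Hom(\CS_P,\CS_Q),
\end{equation}
characterized by the property that corresponding morphisms induce the same operator $B_M\to B_L$. They therefore respect composition and are compatible with enlarging the truncation.

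There are no morphisms in other degrees, by projectivity of $\Pi_P$ and by Proposition \ref{prop:bruhat}. A Noetherian $\oo$-algebra $\Lambda$ has finite Tor-dimension over $\oo$. As $\CS_P$ is coherent, the derived Hom commutes with base change to $\Lambda$. The modules \eqref{eq:iso} are flat, so all of this remains true over $\Lambda$.

Thus the truncations of the $\Pi_P$ span an ordinary additive category, and \eqref{eq:iso} embeds it fully faithfully in $\IndCoh(X_{G,\Lambda})$. These objects are compact projective generators of $\Rep_\Lambda(G)^\gen$. So the embedding extends uniquely to a functor $\LLC_G$ preserving colimits. It is fully faithful, because it is so on the generators and their images are compact. Taking $P=G$ and the colimit over truncations gives $\LLC_G(\cW_G)=\CO_{X_G}$. The functors $\LLC_M$ are defined in the same way.

Finally let $P\subset Q$. Transitivity of induction and base change give $i_Q^G\Pi_{P\cap L}\cong\Pi_P$ and $\Eis_Q\CS_{P\cap L}\cong\CS_P$. There are natural maps $\Hom(\cW_L,-)\to\Hom(\cW_G,i_Q^G-)$ and $\Gamma\to\Gamma\circ\Eis_Q$. On these objects they are the identity of $E_M$ and of $B_M$. So neither $i_Q^G$ nor $\Eis_Q$ changes the operator attached to a morphism. It follows that $\LLC_G\circ\, i_Q^G$ and $\Eis_Q\circ\LLC_L$ agree on the ordinary category of generators, over $\oo$ or $\CC$ and hence over $\Lambda$. Both functors preserve colimits, so they are isomorphic.
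\end{proof}

\subsection{Classical groups and their relatives}
\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
For a classical group, $\pi_1(\hG)_{\mathrm{tors}}$ has order at most two. So Theorem \ref{thm:A} follows from Theorems \ref{thm:D} and \ref{thm:C}(2). Theorem \ref{thm:B} follows from Proposition \ref{prop:isogeny} and Theorem \ref{thm:C}(1).
\end{proof}

\appendix
\section{Generic supercuspidal correspondences}

We recall that Fargues and Scholze attach a semisimple parameter to every irreducible representation. It is compatible with twists, central characters, products, parabolic induction, and restriction along maps inducing isomorphisms of adjoint groups \cite[Theorem I.9.6]{FS}. When $\ell\nmid|\pi_1(\hG)_{\mathrm{tors}}|$, it comes from a homomorphism from $B_G$ to the Bernstein centre over $\oo$ \cite[\S IX.5]{FS}.

\subsection{Classical groups}
\begin{prop}\label{prop:classical}
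For a classical group $G$, the local Langlands correspondence restricts to a generic supercuspidal correspondence. It is weakly integral at every $\ell\nmid2p$.
\end{prop}
\begin{proof}
We use the correspondence of Arthur and Mok \cite{Ar,Mok}. For unitary and special orthogonal groups its semisimplification is that of Fargues and Scholze, and this removes the ambiguity by the outer automorphism in the even orthogonal case \cite[\S1.3]{DvHKZ}. Every tempered packet has exactly one generic member \cite{At}. This member is supercuspidal exactly when the parameter is; see \cite[\S7]{DHKM3} and \cite[Appendix A]{HSX}. This gives the bijections and (a). Weyl elements permute and dualize the general linear factors, and may apply the outer automorphism to an even orthogonal factor. The correspondence respects these operations, which gives (b). Condition (c) is Langlands' formula for the Plancherel measure; see \cite{Sh}, \cite[\S2.3]{Ar} and \cite[\S3.3]{Mok}.

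For unitary and special orthogonal groups, weak integrality follows from the homomorphism to the Bernstein centre. Let $G=\Sp_{2n}$ and $N=2n+1$. Girsch and Kurinczuk \cite{GK} show that the generic transfer to $\GL_N$ is interpolated by an integral homomorphism $E_{\GL_N}\to E_G$. Their theory requires $\sqrt q$ and $\mu_{4p^\infty}$, which $\oo$ contains. Also $B_{\GL_N}=E_{\GL_N}$ by \cite{HM}. So it suffices to show that $B_{\GL_N}\to B_G$ is surjective.

Over an infinite field of characteristic not two, the invariants of tuples in $\SO_N$ are generated by the coefficients of the characteristic polynomials of words \cite{Zu}. By (S1), the cokernel of our map therefore vanishes after tensoring with $k$ and with $K$. It is a finitely generated module by (S2), so it is zero. Levi subgroups are treated factor by factor.
\end{proof}

\subsection{Similitude groups and isogenies}
\begin{prop}\label{prop:isogeny}
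Every group as in Theorem \ref{thm:B} has a generic supercuspidal correspondence.
\end{prop}
\begin{proof}
Call a correspondence for $G$ \emph{natural} if it commutes with twisting by all characters of $(G/G_\der)(F)$ and respects central characters on $Z(G)^\circ(F)$.

\emph{Restriction.} Let $H\subset\widetilde H$ have the same derived group, and let $X$ be the group of characters of $(\widetilde H/H)(F)$. Let $M\subset\widetilde M$ be corresponding Levi subgroups. By uniqueness of Whittaker functionals, a generic supercuspidal $\widetilde\sigma$ of $\widetilde M$ restricts to $M$ without multiplicity, and has exactly one generic constituent $\sigma$. By Clifford theory, $\widetilde\sigma\mapsto\sigma$ is surjective and its fibres are the $X$-orbits. The projection $\widetilde\phi\mapsto\phi$ of supercuspidal parameters has the same two properties \cite{Lab}. The divisors in (c) are compatible with these maps. So a natural correspondence for $\widetilde H$ induces one for $H$.

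\emph{Similitude groups.} The groups $\GL_n$ and $\SO_{2n+1}$ have natural correspondences. We now treat $\widetilde G=\mathrm{GU}_n$, $\GSp_{2n}$, $\GSO_{2n}$ and $\GSO_{2n}^*$, applying the previous paragraph to the classical subgroup. Each Levi subgroup is a product of general linear groups and at most one similitude group of the same type. Let $\sigma$ have parameter $\phi$, and choose lifts $\widetilde\sigma$ and $\widetilde\phi$.

The stabilizer of $\widetilde\phi$ in $X$ is the image of the connecting homomorphism $\alpha:Z_{\hM}(\phi)\to X$. It contains the characters trivial on $\widetilde M(F)$. The stabilizer of $\widetilde\sigma$ is the annihilator of $\{g\in\widetilde M(F):\sigma^g\cong\sigma\}$. By Kaletha's theorem on change of Whittaker datum \cite[Theorem 3.3]{Ka}, $\sigma^g$ is the member of the packet indexed by the quadratic character $s\mapsto\alpha(s)(g)$. Hence $\mathrm{Stab}(\widetilde\phi)\subset\mathrm{Stab}(\widetilde\sigma)$, and for symplectic groups equality holds; see also \cite[\S4]{Xu}.

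In the unitary and orthogonal cases, the Fargues--Scholze map for $\widetilde M$ is an $X$-equivariant lift of $\Phi_M$. The inclusion of stabilizers makes it bijective. It satisfies (a) and (b) and is natural, by its general properties.

For $\GSp_{2m}$ with $m\ge1$ we choose a lift. The central character of $\sigma$ takes the value $\epsilon(1/2,\phi)$ at $-1$ \cite{Lap}. By Deligne's theorem on orthogonal root numbers \cite{De}, so does the central character prescribed by $\widetilde\phi$. The latter thus differs from the central character of $\widetilde\sigma$ by a square, and after twisting $\widetilde\phi$ the two agree. Make one such choice for each $\sigma$, and put $\widetilde\Phi(\widetilde\sigma\otimes\chi)=\widetilde\phi\otimes\chi$. As the stabilizers are equal, this is a well-defined bijection.

Extend it to the Levi subgroups $\prod\GL_{m_i}\times\GSp_{2m}$ factor by factor, with $\GSp_0=\GL_1$. Weyl conjugations are composed of permutations and of the automorphisms $(a,g)\mapsto(\nu(g)\,{}^ta^{-1},g)$, where $\nu$ is the similitude character. Such an automorphism sends $\tau\boxtimes\widetilde\sigma$ to $\tau^\vee\boxtimes(\widetilde\sigma\otimes\omega_\tau)$. Its dual sends $(\phi_\tau,\widetilde\phi)$ to $(\phi_\tau^\vee,\widetilde\phi\otimes\det\phi_\tau)$. So (b) holds, and the correspondence is natural.

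\emph{The general case.} Let $\widetilde G$ be a product of Weil restrictions of the groups just treated, such that $\widetilde G_\der$ covers $G_\der$. Its centre $Z$ is an induced torus. Put $H=G\times_{G_{\mathrm{ad}}}\widetilde G$. Then $G=H/Z$ and $H_\der\cong\widetilde G_\der$. The group $H$ embeds in $\widetilde G\times H/H_\der$, with the same derived group. This product has a natural correspondence, by Shapiro's lemma and the correspondence for tori. By restriction, so does $H$.

Since $Z$ is induced, $H(F)\to G(F)$ is surjective, and likewise for Levi subgroups. So the representations of a Levi subgroup $M/Z$ of $G$ are those of $M$ that are trivial on $Z(F)$. The group $\widehat Z^{W_F}$ is connected, so it is the image of $Z(\widehat H)^{W_F}$. Hence the conjugacy classes of parameters for $M/Z$ correspond bijectively to those for $M$ with trivial image in $H^1(W_F,\widehat Z)$. By compatibility with central characters, the correspondence for $H$ restricts to one for $G$.
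\end{proof}

\end{document}
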